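\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{mainprime}{Theorem 1$'$}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{citethm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SF}{SF}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
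\title{Recognizing rational maps in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How long does it take to decide whether a post-critically finite branched self-cover of the sphere is equivalent to a rational map? The problem is known to be decidable, by a search that comes with no bound on its running time. We show that it can be decided in polynomial time once the number of post-critical points is fixed, with no restriction on the degree or the critical portrait. The algorithm decreases the stretch factor between a conformal structure and its pull-back, and measures this stretch factor on elastic graphs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper bounds the work needed to apply W.~Thurston's characterization of rational maps.

\begin{definition}
A \emph{Thurston map} $f\colon(S^2,P)\to(S^2,P)$ is an orientation-preserving branched cover of degree $d\ge2$, with a finite set $P$ that contains $f(P)$ and the critical values. We write $p=\abs P$. \emph{Equivalence} of Thurston maps is generated by orientation-preserving conjugacy and isotopy relative to~$P$.

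The map is \emph{exceptional} if its orbifold has signature $(2,2,2,2)$. That is, the critical points are simple and there is a four-point set $Z\subset P$ with $f^{-1}(Z)=Z\sqcup\operatorname{Crit}(f)$.
\end{definition}

We describe a Thurston map by a virtual endomorphism of a spine, as in \cite[Section~2]{Thu20}. Name one point of $P$ infinity and join it to the others by $p-1$ disjoint arcs, the \emph{rays}. Let $G_0$ be the rose dual to the rays and let $G_1=f^{-1}(G_0)$. Restricting $f$ and retracting $S^2\setminus P$ onto $G_0$ give two maps
\[
\pi,\varphi\colon G_1\rightrightarrows G_0.
\]
A \emph{presentation} of $f$ records the cover $\pi$ by $p-1$ permutations, and records $\varphi$ by labeling each edge of $G_1$ with a word in the free group $\pi_1(G_0)$. This is the usual wreath recursion. Its \emph{size} $N$ is the degree plus the total length of the words.

A non-exceptional map is equivalent to a rational map exactly when no multi-curve is an obstruction (Theorem~\ref{thm:thurston}). But there are infinitely many multi-curves to test.

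\begin{question}\label{quest}
How long does it take, in terms of $N$, to decide whether $f$ is equivalent to a rational map? If $f$ is obstructed, how long can its shortest obstruction be?
\end{question}

Bonnot, Braverman and Yampolsky \cite{BBY} proved that the problem is decidable, without estimating the running time. To our knowledge, bounds have been found only for special families, even when $p=4$; see Section~\ref{sec:prior}.

\begin{theorem}\label{thm:main}
Fix $p$. There is an algorithm that takes a presentation of size $N$ of a Thurston map whose post-critical set $P$ has $p$ points, and decides in time polynomial in $N$ whether the map is equivalent to a rational map.

If the map is obstructed and not exceptional, it has an obstruction of word length at most $\exp(N^C)$, where $C$ depends only on $p$.
\end{theorem}

Thus the normal coordinates of some obstruction have polynomially many digits. The degree is part of the input, and the map need not be expanding, a topological polynomial, or of hyperbolic type. Section~\ref{sec:iter} proves a version with extra marked points. The proof has four ingredients.

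\medskip

The first ingredient comes from D.~Thurston's positive characterization of rational maps \cite{Thu20}. There a structure is compared to its pull-back by the \emph{stretch factor}, the largest ratio of extremal lengths of multi-curves. The stretch factor is then transferred between surfaces and elastic graphs, with an error that is controlled by local geometry and so does not grow in covers.

We use this idea to compute. For a conformal structure $X$ on $(S^2,P)$ with pull-back $\sigma X$, set
\[
D(X)=\tfrac12\log\SF[\sigma X,X].
\]
The surfaces in \cite{Thu20} are thin neighborhoods of graphs. In Section~\ref{sec:graphs} we prove a comparison of the same kind for the whole punctured sphere, using a graph built from Whitney squares. It lets us evaluate $D$ and approximate $\sigma$ in polynomial time, without finding the coefficients of any rational function.

\medskip

The second ingredient is the main new estimate: $D$ has no almost critical points. Call $X$ \emph{$B$-thick} if every closed hyperbolic geodesic on $X\setminus P$ has length at least $1/B$.

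\begin{theorem}\label{thm:gradient}
For each $p\ge4$ there is a constant $C$ with the following property. Let $f$ be a non-exceptional Thurston map of degree at most $B$, and let $X$ be a $B$-thick structure with $1<\SF[\sigma X,X]\le B$. Then either
\begin{enumerate}
\item $f$ has a Levy cycle whose curves have extremal length at most $C$ on $X$, or
\item the differential of $D$ at $X$ has norm at least $B^{-C}$ in the Teichm\"uller metric.
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{sec:gradient}. It yields a positive certificate that involves no iteration: if a thick structure has stretch factor polynomially close to $1$ and carries no short Levy cycle, then $f$ is equivalent to a rational map (Corollary~\ref{cor:descent}).

\medskip

The third ingredient handles multi-curves that barely fail to be obstructions. Entries of a Thurston matrix are sums of unit fractions, whose common denominator need not be polynomial in~$d$. We therefore cannot assume a polynomial gap between the leading eigenvalue and~$1$. In Section~\ref{sec:almost} we show that an irreducible multi-curve with eigenvalue just below $1$ crosses no irreducible obstruction. We can then cut along it and use induction on~$p$.

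\medskip

The fourth ingredient, in Section~\ref{sec:iter}, is a Lyapunov function for the short curves. Unless one of these multi-curves or an obstruction appears, polynomially many pull-backs return us to a fixed thick part, where Theorem~\ref{thm:gradient} applies again.

\subsection{Prior work}\label{sec:prior}

The algorithm of \cite{BBY} searches for an obstruction and for a realization in parallel. Decidability results for the equivalence problem followed in \cite{SY,BD}. The closest quantitative result is due to Floyd, Parry and Pilgrim \cite{FPP}. They bound the size of an obstruction for nearly Euclidean maps, which have four post-critical points and only simple critical points. Kahn and Park \cite{KP} report work in progress by Kahn and D.~Thurston on quantitative decidability when $p=4$. For topological polynomials there is the tree lifting algorithm \cite{BLMW}. The criterion of \cite{Thu20} applies to maps of hyperbolic type and requires an iterate for which no bound is given.

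Several ideas below have earlier sources. Minimizing displacement in Teichm\"uller space is the method of Bers \cite{Bers}, which Belk, Margalit and Winarski \cite{BMW} applied to Thurston maps. Theorem~\ref{thm:gradient} is a quantitative form of the equality case for the push-forward of quadratic differentials in \cite{DH}; nearly efficient push-forwards were studied by McMullen \cite{McM}. The intersection count in Lemma~\ref{lem:cross} is of the kind used by Pilgrim and Tan \cite{PT}, and cutting along an invariant multi-curve is due to Pilgrim \cite{Pil}. Proposition~\ref{prop:thin} refines the treatment of short curves in \cite{DH}. Extremal length on networks goes back to Duffin \cite{Duf}.

\subsection{Future directions}

Our exponents grow with $p$, and the algorithm is not meant to be practical. We do not know whether the problem is solvable in polynomial time when $p$ is part of the input.

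We also count the words of a presentation at full length. Twisting a map by a product of $n$ Dehn twists can make $N$ exponential in $n$, and Theorem~\ref{thm:main} does not give time polynomial in~$n$. For the Nielsen--Thurston type of a mapping class, such a bound is known \cite{BW}.

\section{Curves and stretch factors}\label{sec:background}

If $p\le3$, every Thurston map is equivalent to a rational map, so assume $p\ge4$. Throughout, $C$ denotes a constant that depends only on $p$ and may change from line to line. The coefficients and degrees of all polynomial bounds may depend on~$p$.

\subsection{Obstructions}

A simple closed curve in $S^2\setminus P$ is \emph{essential} if each side contains at least two points of $P$. A \emph{multi-curve} is a set of disjoint, pairwise non-isotopic essential curves. It has at most $p-3$ elements. For essential curves $\beta,\gamma$, set
\[
M_{\beta\gamma}=\sum_{\widetilde\gamma}\frac1{\deg(f\colon\widetilde\gamma\to\gamma)},
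\]
summing over the components $\widetilde\gamma$ of $f^{-1}(\gamma)$ isotopic to $\beta$. For a multi-curve $\Gamma$, let $\lambda(\Gamma)$ be the spectral radius of $(M_{\beta\gamma})_{\beta,\gamma\in\Gamma}$. Call $\Gamma$ \emph{irreducible} if this matrix is non-zero and irreducible, and an \emph{obstruction} if $\lambda(\Gamma)\ge1$. If $\lambda(\Gamma)>0$, then $\Gamma$ contains an irreducible multi-curve with the same eigenvalue. A \emph{Levy cycle} is a cyclically ordered multi-curve in which each curve is isotopic to a degree one lift of the next. It is an obstruction.

\begin{citethm}[W.~Thurston \cite{DH}; see \cite{BCT} for marked points]\label{thm:thurston}
A non-exceptional Thurston map is equivalent to a rational map if and only if it has no obstruction.
\end{citethm}

\subsection{Teichm\"uller space}

Let $\Teich$ be the Teichm\"uller space of $(S^2,P)$, with Teichm\"uller distance $\dist$. Its cotangent vectors are meromorphic quadratic differentials whose only poles are simple poles in $P$, with norm $\norm q=\int\abs q$. We use the following facts.

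\begin{enumerate}
\item[(T1)] The pull-back map $\sigma=\sigma_f$ is holomorphic and $1$-Lipschitz, with coderivative $f_*$. It has a fixed point if and only if $f$ is equivalent to a rational map \cite{DH,BCT}.

\item[(T2)] For a weighted multi-curve $x=\sum a_i\gamma_i$, the extremal length $\EL_X[x]$ is the norm of the Jenkins--Strebel differential whose cylinders have cores $\gamma_i$ and heights $a_i$. It extends continuously to measured laminations. By \cite{Ker,GM},
\[
\SF[Y,X]\coloneqq\sup_x\frac{\EL_X[x]}{\EL_Y[x]}=e^{2\dist(X,Y)},
\qquad
\sqrt{\EL_X[x]}=\sup_y\frac{i(x,y)}{\sqrt{\EL_X[y]}}.
\]

\item[(T3)] The function $\dist$ is $C^1$ off the diagonal. Its differential at $(X,Y)$ is $(-q,q')$, where $q$ and $q'$ are the initial and terminal differentials, of norm one, of the Teichm\"uller map $X\to Y$ \cite{Ear}.

\item[(T4)] Hyperbolic lengths satisfy $\ell_Y\le e^{2\dist(X,Y)}\ell_X$. Primitive geodesics shorter than $1/2$ are simple and disjoint \cite{Hub}. A simple curve of length $\ell$ has extremal length between $\ell/\pi$ and $\frac12\ell e^{\ell/2}$ \cite{Mas}.

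\item[(T5)] For every essential curve $\beta$,
\[
\frac1{\ell_{\sigma X}(\beta)}\le\sum_{\ell_X(\gamma)<1/2}\frac{M_{\beta\gamma}}{\ell_X(\gamma)}+Cd.
\]
This is \cite[Theorem~7.1]{DH}, applied to filling in the at most $dp$ points of $f^{-1}(P)\setminus P$.
\end{enumerate}

In particular $D(X)=\dist(X,\sigma X)$. This function is $2$-Lipschitz, and $D(\sigma X)\le D(X)$. Where it is positive, its differential is
\begin{equation}\label{eq:dD}
dD=f_*q'-q.
\end{equation}

\subsection{Finite descriptions}\label{sec:finite}

A \emph{$b$-bit configuration} $z$ is a list of $p-1$ Gaussian integers in the square $(0,2^b)^2$, with strictly increasing real parts. Match the downward vertical half-lines from these points with the rays of $(S^2,P)$. This determines a point $X_z\in\Teich$. Fix one such point $X_*$ as a base point.

Extend the rays to an ideal triangulation. Intersection numbers with its edges identify the space of measured laminations with a finite union of rational cones. Every point is within distance $C$ of an integrally weighted multi-curve. Let $\abs x$ be the intersection number of $x$ with the rays, which for a curve is its cyclic word length. By compactness, $\abs x$ is comparable both to the coordinate norm $\norm x$ and to $\sqrt{\EL_{X_*}[x]}$. The intersection number is Lipschitz \cite{Rees,LS}:
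\begin{equation}\label{eq:lip}
\abs{i(x,y)-i(x',y)}\le C\,\norm{x-x'}\,\abs y.
\end{equation}
By running through coordinate vectors, we can list the integrally weighted multi-curves with $\abs x\le B$ in time polynomial in $B$. Their Thurston matrices are found by lifting words to $G_1$ and cyclically reducing the labels.

Let $\Mod$ be the group of mapping classes of $(S^2,P)$ that fix infinity, and set $\norm\psi=e^{\dist(X_*,\psi X_*)}$. This norm is symmetric and sub-multiplicative, and $\abs{\psi x}\le C\norm\psi\abs x$. Applying this to the boundary of a neighborhood of a ray shows that the images of the rays cross the triangulation at most $C\norm\psi$ times. These images determine $\psi$. So in time polynomial in $B$ we can produce a list of mapping classes of norm at most $CB$ that includes all those of norm at most $B$. Each is given, together with its inverse, by words of length at most $CB$.

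\begin{lemma}\label{lem:net}
Given $A\ge1$ and $0<\delta<1$, one can list, in time polynomial in $A$ and $1/\delta$, configurations $z$ such that every $A$-thick structure is within $\delta$ of some $\psi X_z$ with $\psi\in\Mod$.
\end{lemma}

\begin{proof}
Realize the structure by infinity and points $w_1,\dots,w_{p-1}\in\mathbb C$ at minimal distance~$1$. Take a Euclidean minimal spanning tree. If two consecutive edge lengths had ratio greater than $Ce^{2\pi^2A}$, there would be an essential round annulus of modulus greater than $\pi A$, contrary to (T4). So all edge lengths lie in $[1,e^{CA}]$.

Round each edge vector in binary floating point, with relative error at most $\delta/C$. There are polynomially many possible outcomes. Every edge on the tree path from $w_i$ to $w_j$ has length at most $\abs{w_i-w_j}$. Hence the displacement of the points is $(\delta/10)$-Lipschitz, for suitable~$C$. A further displacement of size $\delta/C$ makes the real parts distinct. By Kirszbraun's theorem the total displacement extends to a $(\delta/5)$-Lipschitz map $u$ of the plane. Then $\mathrm{id}+u$ has dilatation at most $e^{2\delta}$. Finally scale, translate and reorder the points.
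\end{proof}

\section{Extremal length on Whitney graphs}\label{sec:graphs}

\begin{definition}
Let $H$ be a finite graph mapped to $S^2\setminus P$, with all elastic lengths equal to $1$. A \emph{representative} of $x=\sum a_i\gamma_i$ is a non-negative combination of closed edge-paths, each homotopic in $S^2\setminus P$ to some $\gamma_i$, in which the paths homotopic to $\gamma_i$ have total weight $a_i$. Its \emph{load} $n(e)$ is the weighted number of traversals of the edge $e$. Set
\[
\EL_H[x]=\inf\sum_e n(e)^2,
\]
with the infimum over representatives.
\end{definition}

This is the extremal length of \cite{Thu20}, minimized over the weighted multi-curves on $H$ that map to $x$.

We now build the graphs. Fix a $b$-bit configuration $z$. For a square $Q$, write $cQ$ for the open concentric square with $c$ times the side. The \emph{Whitney squares} are the maximal dyadic squares $Q$ for which $3Q$ contains no point of $z$. They tile the complement of $z$, and there are at most $C$ of each size. The sides of adjacent squares have ratio at most $2$, and the squares $2Q$ have bounded overlap.

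For $t>b+1$, keep the Whitney squares with side in $[2^{-t},2^t]$. Their union is the sphere with one square \emph{hole} around each point of $P$. Divide each kept square into $k^2$ equal \emph{cells}. The \emph{Whitney graph} $H_0$ has a vertex at the center of each cell, and an edge $e$ for each pair of cells that share a boundary segment $e^*$. We draw $e$ through the midpoint of $e^*$. Let $H_1=f^{-1}(H_0)$.

Label each edge of $H_0$ by the rays it crosses, with a fixed rule for ties. Lifting these words to $G_1$ produces $H_1$, with edge labels that describe its inclusion in $S^2\setminus P$.

\begin{proposition}\label{prop:compare}
If $k\ge C$ and $t\ge b+Cd\log(dk)$, then for every weighted multi-curve~$x$,
\[
1-\frac C{\sqrt k}\le\frac{\EL_{H_1}[x]}{\EL_{\sigma X_z}[x]}\le1+\frac C{\sqrt k}.
\]
The same holds for $H_0$ and $X_z$.
\end{proposition}

\begin{proof}
The second statement is the case where $f$ is the identity, and has the same proof. Let $q$ be the Jenkins--Strebel differential of $x$ on $\sigma X_z$, with horizontal cylinders of circumference $c_i$. Thus $\EL_{\sigma X_z}[x]=\norm q=\sum a_ic_i$. For an edge of $H_1$ set
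\[
u(e)=\int_e\abs{\Re\sqrt q},\qquad v(e)=\int_{e^*}\abs{\Im\sqrt q}.
\]
We claim that
\begin{equation}\label{eq:riemann}
\sum_eu(e)^2,\ \sum_ev(e)^2\le(1+Ck^{-1/2})\norm q.
\end{equation}

Let $Q$ be a lift of a Whitney square, scaled to have side $1$. The square $3Q$ lifts univalently, and on it $q=\phi(\zeta)\,d\zeta^2$ with $\phi$ holomorphic. Put $m_Q=\int_{2Q}\abs q$, so that $\sum m_Q\le C\norm q$. On $Q$ we have $\abs\phi,\abs{\phi'}\le Cm_Q$. So within distance $2/k$ of the center of a cell, $\pm\sqrt\phi$ varies by at most $C\sqrt{m_Q/k}$.

Let $w$ be $k^{-1}\sqrt\phi$ at the center. For the edges leading right and up inside $Q$, both $u$ and $v$ take the values $\abs{\Re w}$ and $\abs{\Im w}$ respectively, up to an error $C\sqrt{m_Q}\,k^{-3/2}$. The sum of the two squares is therefore the $\abs q$-area of the cell, up to $Cm_Qk^{-5/2}$. The edges crossing $\partial Q$ are $O(k)$ in number, and their parts in $Q$ contribute at most $Cm_Qk^{-2}$ each. Summing over cells and squares gives \eqref{eq:riemann}.

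For the lower bound, recall that a closed horizontal trajectory minimizes intersection with the vertical foliation in its homotopy class. So every closed path homotopic to $\gamma_i$ has $u$-length at least $c_i$. Every representative then satisfies $\sum n(e)u(e)\ge\norm q$, and Cauchy--Schwarz applies.

For the upper bound, weight the closed trajectories by transverse measure, and replace each by the sequence of cells it visits. This puts load $v(e)$ on $e$, but we must reroute the trajectories that enter lifted holes. There are at most $dp$ of these holes. Each is a disk containing one point of $f^{-1}(P)$. A simple arc across it is thus homotopic in $S^2\setminus P$ to an arc of its boundary, and we follow the cells along that arc instead. This adds to each of at most $Cdk$ edges a load of at most the $q$-length $L$ of the boundary.

To bound $L$, take the unit disk about the corresponding point of $z$, or the disk outside radius $2^{b+1}$. Uniformize the relevant component of its preimage by $\abs\zeta<1$, so that $f$ is a power map of degree at most $d$. There $\abs q\le C\norm q\,\abs{d\zeta}^2/\abs\zeta$ for $\abs\zeta\le1/2$. The boundary of the hole has length comparable to its distance from $0$, which is at most $C2^{-(t-b)/d}$. Hence $L^2\le C2^{-(t-b)/d}\norm q$. The added load has squared norm at most $Cd^2k\,2^{-(t-b)/d}\norm q\le\norm q/k$. The triangle inequality finishes the proof.
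\end{proof}

\begin{corollary}\label{cor:coarse}
The number $e^{\dist(X_*,X_z)}$ is polynomially bounded in $b$. If $f$ has a presentation of size $N$, then $e^{D(X_*)}$ is polynomially bounded in $N$.
\end{corollary}

\begin{proof}
Use Proposition~\ref{prop:compare} with $k$ constant. Each generator of $\pi_1(G_0)$ is represented by a loop that runs along the top of the large square, straight down to a hole, around it, and back. This loop meets at most $Cb$ cells. So $\EL_{X_z}[x]\le Cb^2\abs x^2$.

Next, every representative of $x$ on $H_1$ satisfies $\abs x\le\sum n(e)\length(\text{label of }e)$. By Cauchy--Schwarz, $\abs x^2$ is at most a polynomial in $N$ times $\EL_{\sigma X_*}[x]$. Both claims follow from (T2).
\end{proof}

\begin{proposition}\label{prop:compute}
Let $z,z'$ be $b$-bit configurations and let $\norm\psi\le B$. The distances from $\psi X_{z'}$ to $X_z$ and to $\sigma X_z$ can be computed to within $\delta$ in time polynomial in $N$, $b$, $B$ and~$1/\delta$.
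\end{proposition}

\begin{proof}
By Corollary~\ref{cor:coarse} and (T1), all three structures are within $\log B'$ of $X_*$, with $B'$ polynomially bounded. On each of them $\sqrt{\EL[x]}\ge\abs x/CB'$. By (T2) and \eqref{eq:lip}, $\sqrt{\EL}$ is then $CB'$-Lipschitz. Scale a lamination that realizes the stretch factor to length $CB'^2/\delta$, and round it to an integrally weighted multi-curve. For large $C$, both extremal lengths change by a factor of at most $1+\delta/10$. So it is enough to compare extremal lengths on a polynomial list of multi-curves. By Proposition~\ref{prop:compare}, we may do so on graphs $H$ of polynomial size.

For non-negative edge lengths $u$, let $\ell_u(\gamma)$ be the least length of a closed edge-path homotopic to $\gamma$. The loads of representatives form a convex subset of the non-negative orthant. Separating it from a ball about the origin gives
\[
\sqrt{\EL_H[x]}=\max\Bigl\{\,\sum a_i\ell_u(\gamma_i)\;:\;u\ge0,\ \sum u(e)^2\le1\Bigr\}.
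\]
The objective is concave, and the loads of shortest paths give a supergradient. The ellipsoid method \cite{GLS} therefore finds the maximum to the required accuracy in polynomial time, once we can find shortest paths.

For this, subdivide edges until each label is a letter or is empty. A closed path represents a cyclically reduced word exactly when it can be cut into the letters of that word, in cyclic order, alternating with subpaths whose labels reduce to the identity. Such subpaths are generated from constant paths and unlabeled edges by concatenation and by enclosure between inverse letters. Their least lengths, for all pairs of endpoints, are found in polynomial time by Knuth's version of Dijkstra's algorithm \cite{Knu}. Dynamic programming along the word then gives $\ell_u(\gamma)$, and the loads of a shortest path in binary.
\end{proof}

We will conjugate $f$ many times, and must keep its presentation from growing.

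\begin{lemma}\label{lem:reduce}
If $D(X_*)\le\log B$, then any presentation of $f$ can be converted, in time polynomial in its size, to one of size polynomial in $B$ and $d$.
\end{lemma}

\begin{proof}
We first show that a small presentation exists. The preimage of the rays is a connected graph dual to $G_1$, with vertex set $f^{-1}(P)$. Join infinity to the other points of $P$ by disjoint arcs that run along a spanning tree of this graph. Each arc crosses each edge of $G_1$ at most once. Let $\psi\in\Mod$ carry these arcs to the rays. Then $f_0=f\circ\psi^{-1}$ has a presentation with words of length at most $p$. Since $\psi\sigma_fX_*=\sigma_{f_0}X_*$, Corollary~\ref{cor:coarse} bounds $\norm\psi$ polynomially in $B$ and $d$. Applying $\psi^{-1}$ to the words gives a small presentation of $f$.

Given any presentation, homotope $\varphi$ to be constant on a spanning tree of $G_1$. The reduced words are now determined up to simultaneous conjugation. Their total length is a convex function on the Cayley tree, so we can minimize it by conjugating one letter at a time. The result is at most $Cd^2$ times as large as any other presentation, since the same operation could be applied to that one.
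\end{proof}

\section{The gradient of the stretch factor}\label{sec:gradient}

Here we prove Theorem~\ref{thm:gradient}. After replacing $B$ by a fixed power, we may assume that $B$ is large in terms of $p$, and that essential annuli in $X\setminus P$ have modulus at most~$B$.

Compose $f$ with the Teichm\"uller map $X\to\sigma X$, which is isotopic to the identity. We may then regard $q$ and $q'$ as flat structures on the same sphere that differ by an affine stretch. They have the same area form, of total area one, and the same order at every point. Their lengths differ by a factor of at most $\sqrt B$, and $f$ is holomorphic from $q'$ to $q$. Metric notions refer to $q$ unless we say otherwise. Put
\[
\eps=\norm{f_*q'-q}.
\]
In view of \eqref{eq:dD}, we must find a short Levy cycle when $\eps<B^{-C}$.

\subsection{Choosing a scale}

Let $\Sigma$ be the union of $P$ and the zeros of $q$, and let $\rho$ be the distance to $\Sigma$. There are at most $2p$ points in $\Sigma$, with total cone angle at most $4\pi p$. So the set $\{\rho=t\}$ has length at most $Ct$, and $\{\rho\le t\}$ has area at most $Ct^2$. Write $\ord\Delta$ for the sum of the orders of $q$ in a disk $\Delta$. By Gauss--Bonnet, the total turning of $\partial\Delta$ is $\pi(2+\ord\Delta)$.

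\begin{lemma}\label{lem:embed}
If $\rho(x)\ge t$, the ball of radius $t/4B$ about $x$ is an embedded Euclidean disk.
\end{lemma}

\begin{proof}
The Euclidean disk of radius $t$ immerses. If two points of the smaller disk have the same image, the transition between them is $\zeta\mapsto\pm\zeta+c$. The minus sign would make the immersion fail at their midpoint. So the transition is a translation by less than $t/2B$. This gives a flat cylinder of height at least $t$ and modulus greater than $B$. Its core has turning zero, so each side has order $-2$ and contains at least two points of $P$. This contradicts the bound on moduli.
\end{proof}

Consider the Voronoi decomposition of the flat sphere with respect to $\Sigma$ \cite[Section~4]{MS}. It has at most $C$ vertices and edges. Along an edge, $\rho^2=a^2+u^2$, where $u$ is an arclength parameter and $2a$ is the length of the dual Delaunay edge. Call these numbers $a$, and the values of $\rho$ at the vertices, \emph{special}. Among the numbers $r=B^{-9m}$ with $1\le m\le C$, there is one for which $[r/2,2B^7r]$ contains no special value. Set
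\[
s=B^4r,\qquad R=B^7r.
\]
From now on we assume that $\eps\le(r/B)^{20}$. This threshold is at least $B^{-C}$, as required.

The region $\{r\le\rho\le R\}$ is a disjoint union of annuli $A_i$, foliated by level curves $\alpha_i(t)$. Let $\Delta_i(t)$ be the disk bounded by $\alpha_i(t)$ on the side where $\rho$ initially decreases, and put
\[
k_i=2+\ord\Delta_i(t).
\]
Call the components of $\{\rho>r\}$ \emph{pieces}. There is at least one, by area. For a piece $V$ and $r<t\le R$, the set $V(t)=V\cap\{\rho\ge t\}$ is a connected surface.

\begin{lemma}\label{lem:pieces}
Every $k_i$ is positive. Every piece has area at least $R^2$, and has at least four boundary curves with $k_i=1$.
\end{lemma}

\begin{proof}
The curve $\alpha_i(t)$ consists of circular arcs of radius $t$, meeting at no more than $C$ concave corners. A corner on a Voronoi edge turns by $-2\arcsin(a/t)$. Here $a\le t$, and so $a<r/2$. Computing the total turning gives
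\[
\pi k_it\le\length\alpha_i(t)\le\pi k_it+Cr.
\]
Take $t=s$. Then $k_i<0$ is impossible. If $k_i=0$, the curve lies in an embedded Euclidean disk by Lemma~\ref{lem:embed}. Its turning is then $\pm2\pi$, a contradiction.

So $A_i$ has area at least $\int_r^R\pi t\,dt\ge R^2$. The complementary disks of a piece contain all zeros and poles of $q$. Hence $\sum(k_i-2)=-4$ over its boundary curves, which gives the last claim.
\end{proof}

\subsection{The map is almost a similarity}

Call a component of the preimage of a piece a \emph{sheet}. The function $g=q'/f^*q$ is holomorphic away from $f^{-1}(\Sigma)$. Call a sheet \emph{large} if $\Re g\ge1/4B$ on it.

\begin{lemma}\label{lem:constant}
We have $\abs g\le2$ on the closure of every sheet. Every piece is covered by a large sheet.
\end{lemma}

\begin{proof}
We have $\int\abs g\,\abs{f^*q}=1$ and
\begin{equation}\label{eq:defect}
\int(\abs g-\Re g)\,\abs{f^*q}=1-\Re\int f_*q'\,\frac{\bar q}{\abs q}\le\eps.
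\end{equation}
Since $(\Im g)^2\le2\abs g(\abs g-\Re g)$, Cauchy--Schwarz gives $\int\abs{\Im g}\,\abs{f^*q}\le\sqrt{2\eps}$.

Put $r_0=r/4B$. By Lemma~\ref{lem:embed}, the closure of a piece is covered by at most $Cr_0^{-2}$ disks of radius $r_0/2$ whose doubles are embedded and miss $\Sigma$. On each lift of such a disk, interior estimates for harmonic functions bound both $\abs{\Im g}$ and the oscillation of $g$ by $C\sqrt\eps\,r_0^{-2}$. A sheet is connected and is covered by at most $Cdr_0^{-2}$ lifts. So $g$ oscillates on its closure by at most $Cd\sqrt\eps\,r_0^{-4}\le B^{-3}$. By \eqref{eq:defect}, $\Re g\ge-\eps/R^2$ somewhere on the sheet. Hence $g$ is within $B^{-2}$ of a constant $c\ge0$ on the closure of the sheet.

The sum of $g$ over a fiber of $f$ is $f_*q'/q$. By the mean value property, this is within $C\eps r_0^{-2}$ of $1$ on every piece. The $d$ constants $c$ in a fiber therefore have sum in $[1/2,3/2]$. Each is at most $3/2$, and one is at least $1/2B$.
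\end{proof}

\begin{lemma}\label{lem:large}
There is $t\in(s,2s)$ such that every $\alpha_i(t)$ lies in a large sheet.
\end{lemma}

\begin{proof}
The set $\Lambda=f^{-1}\{\rho=r\}$ is a finite union of disjoint simple closed curves, and every sheet is a component of its complement. By Lemma~\ref{lem:constant}, its total $q'$-length is at most $Cdr$. Its $q$-length is therefore at most $B^2r$.

By Lemma~\ref{lem:embed}, each curve of $\Lambda$ that meets $\{\rho\ge s/2\}$ bounds a closed disk inside a Euclidean ball. Let $E$ be the union of these disks. Then $E$ has area at most $s^2$, and $\rho(E)$ has measure less than $s$. Choose $t\in(s,2s)\setminus\rho(E)$.

For each piece $V$, the set $V(t)\setminus E$ is obtained by removing finitely many disjoint closed disks from the interior of $V(t)$. It is connected and misses $\Lambda$. Together these sets cover all but area $Cs^2$ of the sphere. A large sheet has area at least $R^2/4B>Cs^2$, so it contains one of them. By Lemma~\ref{lem:constant} there are at least as many large sheets as pieces. So every set $V(t)\setminus E$ lies in a large sheet.
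\end{proof}

Fix this $t$, and drop it from the notation for $\alpha_i$ and $\Delta_i$.

Suppose that a component $\widetilde\alpha$ of $f^{-1}(\alpha_j)$ has degree $e$ and lies in a large sheet. Its turning with respect to $f^*q$ is $\pi ek_j$. Its turning with respect to $q'$ is the same, because $\Re g>0$ along it. Let $\widetilde\Delta$ be the disk that it bounds on the side where $\rho\circ f$ decreases. Since $q$ and $q'$ have the same orders,
\begin{equation}\label{eq:order}
\ord\widetilde\Delta=ek_j-2.
\end{equation}

\begin{lemma}\label{lem:forward}
For each $i$, one of the following holds.
\begin{enumerate}
\item The curve $\alpha_i$ bounds a disk inside its sheet.
\item The curve $\alpha_i$ is isotopic within its sheet to a component $\widetilde\alpha$ of some $f^{-1}(\alpha_j)$. If $e$ is the degree of $\widetilde\alpha$, then $k_i=ek_j$, and the isotopy carries $\Delta_i$ to $\widetilde\Delta$.
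\end{enumerate}
\end{lemma}

\begin{proof}
The curve $\alpha_i$ has $q'$-length at most $C\sqrt B\,s$, and $\abs g\ge1/4B$ along it. So $f(\alpha_i)$ has length at most $CBs<R/8B$. If $f(\alpha_i)$ meets $\{\rho\ge R/2\}$, it lies in an embedded disk inside a piece, and (1) holds.

Otherwise $f(\alpha_i)$ lies in some $A_j$, and $\alpha_i$ is a simple closed curve in an annulus covering $A_j$. Either it bounds a disk there, or it is isotopic to the core $\widetilde\alpha$. Large sheets contain no zeros or poles of $q'$. So \eqref{eq:order} gives $k_i=ek_j$ if the sides agree, and $k_i=-ek_j$ if they do not. Lemma~\ref{lem:pieces} excludes the second case.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gradient}}

Suppose first that some $\alpha_i$ is essential. Sheets miss $P$, so case (2) of Lemma~\ref{lem:forward} holds. The curve $\alpha_j$ is essential too, since inessential curves have inessential lifts. We obtain a self-map $i\mapsto j$ of a finite set. Along a cycle of this map, the relations $k_i=ek_j$ force every degree to be $1$. The isotopy classes in the cycle therefore contain a Levy cycle. The level curves $\alpha_i(t')$ with $s\le t'\le2s$ have length at most $Cs$ and fill an annulus of width $s$. The length-area argument gives $\EL_X[\alpha_i]\le C$, as required.

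Now suppose that no $\alpha_i$ is essential. We show that $f$ is exceptional, contrary to hypothesis.

A disk $\Delta_i$ with $k_i=1$ contains a pole, which is a point of $P$. By Lemma~\ref{lem:pieces}, the complement of any $\Delta_i$ contains at least three points of $P$. So $\Delta_i$ contains at most one. It follows that there is only one piece, since a second would lie in some $\Delta_i$ together with at least three poles. It also follows that each component $\widetilde\Delta$ of $f^{-1}(\Delta_j)$ is a disk with at most one critical point. Hence there is only one sheet, and it is large.

Let $n$ and $\widetilde n$ be the numbers of disks $\Delta_i$ and $\widetilde\Delta$, respectively, that have order $-1$. A disk $\widetilde\Delta$ of order $-1$ contains a point of $P$, which lies in some $\Delta_i$. Both sides of $\alpha_i$ then meet $P$, so case (2) of Lemma~\ref{lem:forward} holds and carries $\Delta_i$ to $\widetilde\Delta$. Thus $k_i=1$. Different disks $\widetilde\Delta$ give different indices $i$, so $\widetilde n\le n$.

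Orders add up to $-4$. Using \eqref{eq:order},
\[
\widetilde n-4=\sum_{\widetilde\Delta}(ek_j-2)_+\ge d\sum_j(k_j-2)_+=d(n-4).
\]
Since $d\ge2$, we get $n=\widetilde n=4$, and $ek_j\le2$ for every $\widetilde\Delta$. Let $Z$ consist of the four points of $P$ in the disks with $k_i=1$. Every critical point is simple and maps to $Z$. The non-critical preimages of $Z$ lie one in each of the four disks $\widetilde\Delta$ of order $-1$. Each of these disks contains a point of $Z$, and that point is the preimage, because $f(P)\subset P$. So $f$ is exceptional.\qed

\begin{corollary}\label{cor:descent}
Let $f$ be non-exceptional of degree at most $B$, and let $X$ be $B$-thick with $\SF[\sigma X,X]\le B$. Then one of the following holds:
\begin{enumerate}
\item $f$ has a Levy cycle whose curves have extremal length at most $C$ on $X$;
\item $f$ is equivalent to a rational map; or
\item some $X'$ with $\dist(X,X')\le1$ has $D(X')\le D(X)-B^{-C}$.
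\end{enumerate}
\end{corollary}

\begin{proof}
Let $\eps$ be half the lower bound of Theorem~\ref{thm:gradient} for the parameter $e^2B$. As in Ekeland's variational principle, let $X'$ minimize $D+\eps\dist(X,\cdot)$ on the closed unit ball about $X$. Then $X'$ is $e^2B$-thick and $D(X')\le D(X)$. If $X'$ is on the boundary, (3) holds. If $D(X')=0$, (2) holds. Otherwise $\norm{dD}\le\eps$ at $X'$, and Theorem~\ref{thm:gradient} gives~(1).
\end{proof}

\section{Almost obstructions}\label{sec:almost}

Set $\eta=d^{-2p^2}$. An \emph{almost obstruction} is an irreducible multi-curve $\Gamma$ with $1-\eta\le\lambda(\Gamma)<1$.

\begin{lemma}\label{lem:cross}
An almost obstruction has intersection number zero with every irreducible obstruction.
\end{lemma}

\begin{proof}
Suppose that the almost obstruction $\Gamma$ crosses the irreducible obstruction $\Gamma'$. Let $M$ be the Thurston matrix of $\Gamma$. Let $U$ and $U'$ be the matrices for $\Gamma$ and $\Gamma'$ that count lifts with weight $1$, and let $\nu$ and $\nu'$ be their spectral radii. Weight $\Gamma'$ by a positive eigenvector $h$ of $U'$, and put $J_\gamma=i(\gamma,h)$ for $\gamma\in\Gamma$.

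Put the two multi-curves in minimal position. A degree $e$ lift of $\gamma$ crosses the preimage of $h$ with total weight $eJ_\gamma$. This preimage contains a copy of $\nu'h$. So if the lift is isotopic to $\beta\in\Gamma$, then
\[
eJ_\gamma\ge\nu'J_\beta.
\]
By irreducibility every $J_\gamma$ is positive. Each term $1/e$ of $M_{\beta\gamma}$ is at most $J_\gamma/(\nu'J_\beta)$, so
\[
M_{\beta\gamma}\le\widehat M_{\beta\gamma}\coloneqq\frac{U_{\beta\gamma}J_\gamma}{\nu'J_\beta}.
\]
The matrix $\widehat M$ has spectral radius $\nu/\nu'$. Exchanging the two multi-curves gives $1\le\lambda(\Gamma')\le\nu'/\nu$. So $\widehat M$ has spectral radius at most $1$.

Suppose that two terms of some entry $M_{\beta\gamma}$ are different. Then $\widehat M_{\beta\gamma}\ge M_{\beta\gamma}+d^{-2}$. Increase this entry of $M$ by $d^{-2}$, to get a matrix $M^+$ with spectral radius $\lambda^+\le1$. Let $x$ be a positive right eigenvector of $M$, and $y$ a positive left eigenvector of $M^+$. Non-zero entries of these matrices are at least $1/d$. So the entries of $x$ have ratios at most $d^p$, and so do those of $y$. Therefore
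\[
1-\lambda(\Gamma)\ge\lambda^+-\lambda(\Gamma)=\frac{d^{-2}y_\beta x_\gamma}{y\cdot x}\ge\frac{d^{-2p-2}}p>\eta.
\]

Otherwise, every entry of $M$ has denominator at most $d$. Then $\det(I-M)$ is a non-zero rational number with denominator at most $d^{p^2}$. Its absolute value is at most $2^p(1-\lambda(\Gamma))$. Again $1-\lambda(\Gamma)>\eta$. Both cases are contradictions.
\end{proof}

Let $\Gamma$ be an almost obstruction. By irreducibility, the essential classes in $f^{-n}(\Gamma)$ form an increasing sequence of multi-curves. Within $p$ steps they stabilize at a multi-curve $\Gamma^*$ whose essential lifts are exactly its own classes.

We recall the decomposition along such a multi-curve \cite{Pil}. For each component $S$ of $S^2\setminus\Gamma^*$, cap the boundary curves by disks with marked centers, called \emph{nodes}. The resulting \emph{small sphere} has between $3$ and $p-1$ marked points. Up to isotopy, exactly one component of $S^2\setminus f^{-1}(\Gamma^*)$ is obtained from $S$ by deleting disks that contain at most one marked point each. The restriction of $f$ to this component extends to a branched cover between small spheres, taking nodes to nodes. The remaining components of $S^2\setminus f^{-1}(\Gamma^*)$ carry only inessential curves and curves of $\Gamma^*$. Each periodic small sphere has a \emph{return map}.

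\begin{proposition}\label{prop:cut}
Suppose that $\lambda(\Gamma^*)<1$. Then every return map has degree at least $2$ and is not exceptional, and $f$ is obstructed if and only if some return map is obstructed.

Presentations of the return maps can be computed in time polynomial in $N$ and $\abs\Gamma$. An obstruction of a return map gives an obstruction of $f$ that is longer by at most a polynomial factor.
\end{proposition}

\begin{proof}
Every return map has a cycle of nodes. Homeomorphisms and exceptional maps have no periodic critical points. For such a return map, this cycle would give a Levy cycle in $\Gamma^*$. This proves the first assertion.

Let $\Gamma'$ be an irreducible obstruction of $f$. It is contained in $f^{-n}(\Gamma')$ up to isotopy, so by Lemma~\ref{lem:cross} it does not cross $\Gamma^*$. If it shared a curve with $\Gamma^*$, irreducibility would give $\Gamma'\subset\Gamma^*$, which is impossible. So each of its curves is essential in a small sphere. Among such curves, the entries $M_{\beta\gamma}$ are the same for $f$ and for the induced map of small spheres. By irreducibility, $\Gamma'$ lies on one cycle of small spheres, of period $m\le p$. A diagonal block of the $m$th power of its matrix has spectral radius at least $1$, so a return map is obstructed.

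Conversely, take an obstruction of a return map of period $m$, and pull it back $m-1$ times around the cycle. The union of the essential curves obtained is an obstruction of $f$. Each pull-back multiplies word length by at most $N$.

It remains to find presentations. The length of $\Gamma^*$ is polynomially bounded. Some mapping class of polynomially bounded norm carries $\Gamma^*$ into a fixed finite list of multi-curves. Indeed, overlay $\Gamma^*$ with the triangulation and draw new rays along a spanning tree of the overlay. If the tree is chosen to contain all but one edge of each curve, the new rays cross $\Gamma^*$ at most $C$ times and the old rays polynomially many times. We find such a mapping class by enumeration and conjugate by it.

Each $\pi_1(S\setminus P)$ is now one of a fixed finite list of subgroups of $\pi_1(G_0)$, with a fixed geometric basis. Compute the presentation of $f^m$ and restrict it to this subgroup. Select the component of the cover whose image under $\varphi$ is conjugate to the same subgroup, conjugate its labels into the subgroup, and rewrite them in the basis. Stallings folding \cite{Sta} does this in polynomial time.
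\end{proof}

\section{Iteration and descent}\label{sec:iter}

\subsection{Returning to the thick part}

Fix $K\ge2$. Call $X$ \emph{quiet} if $\SF[\sigma X,X]\le K$ and the multi-curve of geodesics shorter than $1/2$ on $X$ has eigenvalue less than $1-\eta$.

\begin{proposition}\label{prop:thin}
There are $A$, $A'$, $T$ and $V$, polynomially bounded in $d$ and $K$, with the following property. Let $X_0,\dots,X_j$ be quiet, with $X_0$ being $100A$-thick and $\dist(X_{i+1},\sigma X_i)\le1/4V$ for all $i$. Then $X_j$ is $A'$-thick. If $j\ge T$, it is $A$-thick.
\end{proposition}

\begin{proof}
Write $m_X=1/\ell_X$, and put $A_0=2(Kd)^p$. Let $X$ be quiet and suppose $m_X(\gamma)>A_0$. An essential lift $\beta$ of $\gamma$ satisfies
\[
\ell_X(\beta)\le K\ell_{\sigma X}(\beta)\le Kd\,\ell_X(\gamma).
\]
So the first $p$ generations of essential lifts of $\gamma$ are all shorter than $1/2$ on $X$. There are at most $p-3$ such curves, so these generations already contain all iterated essential lifts.

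Let $M$ be the Thurston matrix of this multi-curve. Its entries are at most $d$, and $\abs{\det(I-M)}\ge\eta^p$. Let $v(\gamma)$ be the sum of column $\gamma$ of $(I-M)^{-1}=\sum_{n\ge0}M^n$. This number depends only on $f$ and $\gamma$, and not on $X$. By Cramer's rule, $1\le v(\gamma)\le V$ with $V=C(d/\eta)^p$. Moreover
\begin{equation}\label{eq:v}
\sum_\beta M_{\beta\gamma}v(\beta)=v(\gamma)-1\le(1-1/V)\,v(\gamma).
\end{equation}
Define
\[
W(X)=\sum_{m_X(\gamma)>A_0}v(\gamma)\bigl(m_X(\gamma)-A_0\bigr).
\]
Then $X$ is $(A_0+W(X))$-thick.

Put $A_1=pdA_0+Cd$. By (T4) and (T5),
\[
m_{X_{i+1}}(\beta)\le e^{1/2V}\Bigl(\sum_\gamma M_{\beta\gamma}\bigl(m_{X_i}(\gamma)-A_0\bigr)_++A_1\Bigr).
\]
Multiply by $v(\beta)$ and sum over the at most $p$ curves that contribute to $W(X_{i+1})$. By \eqref{eq:v},
\[
W(X_{i+1})\le e^{-1/2V}W(X_i)+2pVA_1.
\]
Hence $W(X_j)\le e^{-j/2V}W(X_0)+8pV^2A_1$. Take $A\ge A_0+8pV^2A_1+1$. Then $W(X_0)\le100pVA$, and we may take $A'=A+100pVA$ and $T=\lceil2V\log(100pVA)\rceil$.
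\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The induction needs extra marked points, so we prove the following statement.

\begin{mainprime}
Fix $p$. Given a presentation of size $N$ of a non-exceptional Thurston map with $p$ marked points, one can decide in time polynomial in $N$ whether it is equivalent to a rational map. If it is not, it has an obstruction $\Gamma$ with $\abs\Gamma\le\exp(N^C)$.
\end{mainprime}

\begin{proof}
We use induction on $p$. For $p\le3$ there is nothing to do.

\emph{Parameters.} By Corollary~\ref{cor:coarse}, choose a polynomially bounded $K\ge e^{2D(X_*)+2}$. Take $A,A',T,V$ from Proposition~\ref{prop:thin}, with $A$ large enough that $X_*$ is $A$-thick. Let $\eps<1$ be the decrease given by Corollary~\ref{cor:descent} for $B=\max(d,K,A)$. Set
\[
\delta=\min\bigl(\eps/48T,\ 1/12V\bigr).
\]
Use Lemma~\ref{lem:net} to list configurations that approximate all $KA'$-thick structures to within $\delta$, and include the configuration of $X_*$. All these parameters, and the reciprocals of $\eps$ and $\delta$, are polynomially bounded in $N$.

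\emph{States.} A state consists of a conjugate of $f$ and a listed configuration $z$. It represents the point $X=X_z$, and we will always have $e^{2D(X)}\le K$. The initial state is $f$ with $X_*$.

By Corollary~\ref{cor:coarse}, if $z'$ is listed and $\psi X_{z'}$ is within $2+\log K$ of $X$, then $\norm\psi$ is polynomially bounded. So Section~\ref{sec:finite} gives a polynomial list of \emph{candidates} $\psi X_{z'}$ that includes all such points. By Proposition~\ref{prop:compute}, applied to $f$ and to $\psi^{-1}f\psi$, we can compute three numbers for each candidate to within $\delta$: its distance to $X$, its distance to $\sigma X$, and its value of $D$.

To move to a candidate, replace $f$ by $\psi^{-1}f\psi$ and $z$ by $z'$, and apply Lemma~\ref{lem:reduce}. Since $D(X_*)\le D(X_{z'})+2\dist(X_*,X_{z'})$, the sizes of all the resulting presentations are bounded by one fixed polynomial in~$N$.

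\emph{Scanning.} At every state, including the first, examine all multi-curves up to a polynomial word length. By Corollary~\ref{cor:coarse} and (T4), we can choose this length to cover the curves shorter than $1/2$ on $X$ and the Levy cycles of Corollary~\ref{cor:descent}. Their eigenvalues can be compared with $1$ and $1-\eta$ in exact arithmetic, because a non-negative matrix $M$ has spectral radius less than $c>0$ exactly when $cI-M$ has a non-negative inverse.

If we find an obstruction, we stop. If we find an almost obstruction $\Gamma$, we compute $\Gamma^*$. Either $\Gamma^*$ is an obstruction, or Proposition~\ref{prop:cut} reduces the problem to at most $p$ non-exceptional maps of polynomial size with fewer marked points. In that case we finish by induction and Theorem~\ref{thm:thurston}. If we find neither, then $X$ is quiet, and we continue.

\emph{Rounds.} Each round begins at an $A$-thick point $X$, and has two stages.
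\begin{enumerate}
\item Among the candidates at computed distance at most $1+2\delta$ from $X$, look for one whose computed value of $D$ is smaller than that of $X$ by at least $\eps/2$. If there is one, move to it. If there is none, report that $f$ is equivalent to a rational map.
\item Repeat $T$ times: move from the current point $X$ to the candidate with least computed distance to $\sigma X$.
\end{enumerate}

The report in the first stage is correct. Alternative (1) of Corollary~\ref{cor:descent} was excluded by the scan. Under alternative (3), a candidate within $\delta$ of $X'$ would show a computed decrease of at least $\eps-4\delta\ge\eps/2$. So alternative (2) holds.

If we move in the first stage, then $D$ decreases by at least $\eps/4$. We move a distance at most $2$, so the new point is $100A$-thick.

During the second stage, Proposition~\ref{prop:thin} shows inductively that the current point $X$ is $A'$-thick. So $\sigma X$ is $KA'$-thick, and the chosen candidate is within $3\delta\le1/4V$ of it. Since $D(\sigma X)\le D(X)$, each of these moves increases $D$ by at most $6\delta$. The whole stage increases it by at most $\eps/8$, and ends at an $A$-thick point.

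Thus the bound $e^{2D}\le K$ persists, and each complete round lowers $D$ by at least $\eps/8$. There are at most $4\eps^{-1}\log K$ complete rounds. Hence the algorithm runs in polynomial time.

Finally, suppose $f$ is obstructed. The last conjugate has an obstruction that either has polynomial length or comes from a return map. By induction, its length is at most $\exp(N^C)$. The total conjugating class is a product of polynomially many classes of polynomially bounded norm, so its norm is at most $\exp(N^C)$. Undoing the conjugation gives the stated bound.
\end{proof}

To finish the proof of Theorem~\ref{thm:main}, consider an exceptional map with $P$ equal to its post-critical set. We recognize this case from the local degrees and the action on $P$, which are found by lifting the peripheral loops. The map lifts to the torus that double covers the sphere with branching over $P$, and acts on the homology of this torus by an integer matrix. The pull-back map is the corresponding M\"obius transformation of the upper half-plane \cite[Section~9]{DH}. It has a fixed point exactly when the matrix is scalar or has non-real eigenvalues.

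To find the matrix, kill the squares of the peripheral loops in $\pi_1(G_0)$, which gives $\mathbb Z^2\rtimes\mathbb Z/2$. On translations, $\varphi_*\pi_*^{-1}$ is the inverse matrix, up to sign. Each of two basis translations has a power, with exponent at most $d$, that lifts to a loop in $G_1$. Reading the labels of these two loops gives the matrix in polynomial time.\qed

\end{document}
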